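\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Kbar}{{\overline{K}}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\hmin}{h_{\min}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Manin maps and uniform boundedness of \\ preperiodic solutions of differential equations}
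\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d \ge 2$ over a one-variable function field of
characteristic~$0$.
If $f$ is isotrivial or Latt\`es, then its preperiodic points satisfy a common algebraic
differential equation; in the Latt\`es case this is Manin's equation.
We prove that no other map has this property.
In fact, for any other map, an equation of order $r$ and degree $m$ has at most $C^{m(r+1)}$
solutions that are preperiodic, or merely of small canonical height, where $C$ depends only on $d$.
In several variables, every set of preperiodic points has the same Kolchin and Zariski closures.
For complex non-Latt\`es maps with transcendental moduli, we deduce uniform bounds on the number of
preperiodic points that come from a finite rank subgroup of an elliptic curve
or from an isogeny class.
\end{abstract}

\maketitle

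%****************************************************************************
\section{Introduction}\label{S:introduction}

\subsection{Manin maps}

Let $k$ be an algebraically closed field of characteristic~$0$,
and let $K$ be the function field of a curve over $k$.
Fix a nonzero $k$-derivation $\delta$ of $K$, and extend it to an algebraic closure $\Kbar$.
By a \defi{differential equation} of order at most $r$ and degree at most $m$, we mean an equation
\begin{equation}\label{E:ODE}
	P(x,\delta x,\ldots,\delta^r x)=0,
\end{equation}
where $P \in \Kbar[Y_0,\ldots,Y_r]$ is nonzero and has total degree at most $m$.
We always take $m \ge 1$, and solutions are taken in $\Kbar$.

Let $E$ be the elliptic curve $y^2=x(x-1)(x-s)$ over $\Kbar$, with $\delta s \ne 0$.
Manin~\cite{Manin1963} constructed a homomorphism $M \colon E(\Kbar) \to \Kbar$
given by a differential expression of order~$2$.
Since $M$ kills torsion, the $x$-coordinates of all torsion points satisfy one differential equation.
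Such equations are the starting point for the work of Buium~\cite{Buium1992} and
Hrushovski~\cite{Hrushovski1996} on the Mordell--Lang conjecture over function fields,
and for the uniform bounds of Hrushovski and Pillay~\cite{HP2000}.

In dynamics, preperiodic points take the place of torsion points.
Which rational maps have an analogue of Manin's equation?
We know of no earlier answer, even for $z^2+t$ over $\C(t)$.

Let $f \in \Kbar(z)$ have degree $d \ge 2$, and let $\hhat_f$ be its canonical height,
normalized relative to $K$.
Call $f$ \defi{isotrivial} if it is conjugate over $\Kbar$ to an element of $k(z)$,
and \defi{Latt\`es} if it is a finite quotient of a self-map of a genus~$1$ curve.

\begin{theorem}\label{T:classification}
The following are equivalent:
\begin{enumerate}[\upshape (a)]
\item\label{I:special} The map $f$ is isotrivial or Latt\`es.
\item\label{I:all} Some differential equation holds at every preperiodic point of $f$ in $\Kbar$.
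\item\label{I:infinitely many} Some differential equation has infinitely many preperiodic solutions.
\item\label{I:small} Some differential equation has distinct solutions $x_1,x_2,\ldots$
with $\hhat_f(x_i) \to 0$.
\end{enumerate}
\end{theorem}

\subsection{Uniform boundedness}

Let $h(f)$ be the Weil height of the point of $\PP^{2d+1}$ given by the coefficients of $f$,
and let $\hmin(f)$ be the infimum of $h$ on the conjugacy class of $f$.
If $f$ is neither isotrivial nor Latt\`es, then $\hmin(f)>0$; see Lemma~\ref{L:heights}.
Theorem~\ref{T:classification} will be deduced from our main result:

\begin{theorem}\label{T:uniform}
For each $d \ge 2$ there exists $C=C(d)>1$ with the following property.
Let $f \in \Kbar(z)$ be of degree $d$, and neither isotrivial nor Latt\`es.
Then a differential equation of order at most $r$ and degree at most $m$
has at most $C^{m(r+1)}$ solutions $x \in \Kbar$ satisfying
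\[
	\hhat_f(x) \le C^{-m(r+1)} \, \hmin(f).
\]
\end{theorem}

The constant does not depend on $K$, on $\delta$, on $f$, or on the coefficients of the equation,
and nothing is assumed about the degrees $[K(x):K]$.

\begin{remark}
Any set of fewer than $\binom{m+r+1}{m}$ points satisfies an equation of order at most $r$
and degree at most $m$, so the bound must grow with both $r$ and $m$.
We do not know its true order of growth.
\end{remark}

\begin{remark}
The closest earlier result is Baker's theorem~\cite{Baker2009},
proved for polynomials by Benedetto~\cite{Benedetto2005}:
a non-isotrivial map has only finitely many $K$-rational points of sufficiently small canonical height.
For $K=k(t)$, the elements of $K$ of bounded height satisfy a common Wronskian equation,
so Theorem~\ref{T:uniform} contains Baker's theorem for non-Latt\`es maps over $k(t)$.
In another direction, finiteness for points lying on curves of bounded gonality
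is proved in \cite{DP2020} for preperiodic points of $z^d+c$,
and in \cite{JX2026} for one-parameter families.
Those results do not apply here, since the solutions of one differential equation
can define curves of unbounded gonality.
The hypertranscendence theorem of Becker and Bergweiler~\cite{BB1995} has similar exceptions,
but it concerns differentiation in the dynamical variable.
\end{remark}

To prove Theorem~\ref{T:uniform}, we compare two descriptions of a set of solutions
at a place of $K$.
On the one hand, the solutions of \eqref{E:ODE} cannot meet every disk in a binary tree of disks
of depth $m(r+1)$; see Section~\ref{S:trees of solutions}.
The argument uses the dominant degree of a differential polynomial,
a notion from the Newton polygon method \cite{ADH2017}.

On the other hand, at a place where $f$ has a repelling cycle,
inverse branches of $f$ produce binary trees of every depth.
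For $z^d+c$, such trees come from the symbolic dynamics at $c=\infty$ used in
\cite[Lemma~1]{Morton1996} and \cite[Section~4.2]{DP2020}.
In Section~\ref{S:repelling} we construct them for arbitrary $f$, with uniform estimates.
A set that misses one of the disks has large energy,
by the method of Favre and Rivera-Letelier~\cite{FRL2006} recalled in Section~\ref{S:energy}.
McMullen's theorem on multipliers supplies enough such places,
as in Ingram's work on the critical height~\cite{Ingram2018}.
Summing the energies over all places then contradicts the smallness of the heights;
see Section~\ref{S:global}.

\subsection{Several variables}

The next theorem says that differential equations impose no conditions
on tuples of preperiodic points beyond those imposed by polynomial equations.

\begin{theorem}\label{T:several variables}
Suppose that $f$ is neither isotrivial nor Latt\`es.
Let $\Sigma \subseteq \Kbar^n$ be a set of points whose coordinates are preperiodic for $f$.
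Then every differential polynomial over $\Kbar$ that vanishes on $\Sigma$
vanishes on the Zariski closure of $\Sigma$ in $\Kbar^n$.
\end{theorem}

\begin{remark}
By the theorem of Ghioca, Nguyen, and Ye~\cite{GNY2018},
the closure of $\Sigma$ in $(\PP^1)^n$ is a finite union of subvarieties
preperiodic under $(f,\ldots,f)$.
So Theorem~\ref{T:several variables} extends the dynamical Manin--Mumford theorem for this map
from polynomial systems to differential systems.
We do not prove a uniform version of it, nor a version with different maps on different coordinates.
\end{remark}

\subsection{Complex maps with transcendental moduli}

Theorem~\ref{T:uniform} has consequences whose statements involve no derivation.

\begin{corollary}\label{C:complex}
Fix $d \ge 2$ and $\rho \ge 0$.
There exists $B=B(d,\rho)$ such that if $f \in \C(z)$ has degree $d$,
is not Latt\`es, and is not conjugate to an element of $\Qbar(z)$,
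then each of the following sets contains at most $B$ preperiodic points of $f$:
\begin{enumerate}[\upshape (a)]
\item\label{I:subspace} any $\Qbar$-subspace of $\C$ of dimension at most $\rho$;
\item\label{I:elliptic} the set of $x$-coordinates of a subgroup $\Gamma \subseteq E(\C)$
with $\dim_\Q (\Gamma \otimes \Q) \le \rho$, where $E$ is any elliptic curve
$y^2=x^3+a_2x^2+a_4x+a_6$ over $\C$;
\item\label{I:isogeny} the set of $j$-invariants in any isogeny class of elliptic curves over $\C$.
\end{enumerate}
\end{corollary}

Theorem~\ref{T:several variables} and Corollary~\ref{C:complex} are proved in
Sections \ref{S:several variables} and~\ref{S:complex}.

%****************************************************************************
\section{Trees of solutions}\label{S:trees of solutions}

A \defi{tree of depth $j$} is a family of closed disks $D_w$,
indexed by the words $w$ of length at most $j$ in the alphabet $\{0,1\}$,
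such that $D_{w0}$ and $D_{w1}$ are disjoint subsets of $D_w$ whenever $|w|<j$.
A set \defi{fills} the tree if it meets every $D_w$.

In this section, a disk is a subset $D=a+t^\mu k[[t]]$ of $k((t))$, and we write $\mu(D)=\mu$.
Let $\theta = t \, d/dt$, and let $\nabla x = (x,\theta x,\ldots,\theta^r x)$.

\begin{proposition}\label{P:no tree}
Let $P \in k((t))[Y_0,\ldots,Y_r]$ be nonzero and of total degree at most $m$.
Then the set $Z=\{x \in k((t)) : P(\nabla x)=0\}$ fills no tree of depth $m(r+1)$.
\end{proposition}

\begin{proof}
Let $D=a+t^\mu k[[t]]$ be a disk meeting $Z$.
Multiply $P(\nabla a + t^\mu Y)$ by a power of $t$ so that its coefficients lie in $k[[t]]$
and are not all divisible by $t$.
Let $P_{D,a} \in k[Y_0,\ldots,Y_r]$ be the reduction modulo $t$.
Since $\theta$ preserves $t^\mu k[[t]]$, changing the center $a$ changes $P_{D,a}$ by a translation.
Hence the degree $e(D)$ of $P_{D,a}$ and its homogeneous part $T_D$ of top degree
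depend only on $D$.
Taking $a \in Z$ gives $P_{D,a}(0)=0$, so $1 \le e(D) \le m$.

\emph{Step 1: If $D' \subsetneq D$ are disks meeting $Z$, then $e(D') \le e(D)$.
If equality holds, then $T_{D'}=T_D$, and $P_{D,a}=T_D$ for every $a \in D'$.}

Take $a \in D'$, and write $P(\nabla a+Y)=\sum_i Q_i(Y)$ with $Q_i$ homogeneous of degree $i$.
Let $v_i$ be the least valuation of a coefficient of $Q_i$.
The nonzero homogeneous parts of $P_{D,a}$ are the reductions of $t^{-v_i}Q_i$
for those $i$ that minimize $v_i+i\mu(D)$.
Let $i_0$ be the least such $i$; the greatest is $e(D)$.
Since $\mu(D')>\mu(D)$, no $i>i_0$ minimizes $v_i+i\mu(D')$.
Thus $e(D') \le i_0 \le e(D)$.
If $e(D')=e(D)$, then $P_{D,a}$ and $T_{D'}$ both equal the reduction of $t^{-v_{i_0}}Q_{i_0}$.

\emph{Step 2: Let $D'$ and $D''$ be disjoint disks meeting $Z$,
let $D$ be the smallest disk containing both, and let $\mu=\mu(D)$.
If $e(D')=e(D'')=e(D)$, then $T_D$ is invariant under translation by all multiples of
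$b_\mu = (1,\mu,\ldots,\mu^r)$.}

Take $a' \in D'$ and $a'' \in D''$.
Then $a''-a'=ct^\mu+\cdots$ with $c \in k^\times$,
so $t^{-\mu}\nabla(a''-a')$ reduces to $cb_\mu$.
Hence $P_{D,a''}(Y)=P_{D,a'}(Y+cb_\mu)$.
By Step~1, this says that $T_D(Y)=T_D(Y+cb_\mu)$.
Thus $T_D$ is invariant under $\Z c b_\mu$, and so under $k b_\mu$,
because $k$ has characteristic~$0$.

\emph{Step 3: Descent.}
Let $s(D)$ be the number of integers $\mu<\mu(D)$ such that $T_D$ is invariant under $kb_\mu$.
Any $r+1$ of the vectors $b_\mu$ span $k^{r+1}$, and $T_D$ is nonconstant, so $s(D) \le r$.
Define
\[
	\omega(D) = (r+1)e(D)-1-s(D).
\]
Then $0 \le \omega(D) < m(r+1)$.
By Step~1, $D' \subseteq D$ implies $\omega(D') \le \omega(D)$,
and the inequality is strict if $e(D')<e(D)$.

Suppose that $Z$ fills a tree $(D_w)$ of depth $j$, and let $|w|<j$.
Let $D \subseteq D_w$ be the smallest disk containing $D_{w0}$ and $D_{w1}$.
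If $e(D_{wi})<e(D)$ for some $i$, then $\omega(D_{wi})<\omega(D)$.
Otherwise, by Steps 1 and~2, the integer $\mu(D)$ is counted by $s(D_{w0})$ but not by $s(D)$,
so $\omega(D_{w0})<\omega(D)$.
In both cases some child of $D_w$ has a smaller value of $\omega$ than $D_w$ has.
Therefore $j \le \omega(D_\emptyset) < m(r+1)$.
\end{proof}

%****************************************************************************
\section{Energy}\label{S:energy}

In this section and the next, $\KK$ is an algebraically closed field,
complete for a nontrivial nonarchimedean absolute value.
Let $[x,y]$ be the chordal metric on $\PP^1(\KK)$.
For $\rho<1$ in $|\KK^\times|$, the \defi{ball} $B(a,\rho)$ is $\{x : [x,a] \le \rho\}$.
A \defi{disk} in $\PP^1(\KK)$ is the image of $\{|z| \le 1\}$ under an element of $\PGL_2(\KK)$.
Every ball is a disk.

Let $f \in \KK(z)$ have degree $d \ge 2$.
Choose a homogeneous lift $F$ whose largest coefficient has absolute value $1$,
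and let $R=-\log|\Res F| \ge 0$.
For $x \in \PP^1(\KK)$ with lift $\tilde{x}$ of norm $1$, let $u(x)=\log\|F(\tilde{x})\|$.
Then $-R \le u \le 0$.
Since $|F(\tilde{x}) \wedge F(\tilde{y})| \le |\tilde{x} \wedge \tilde{y}|$, we have
\begin{equation}\label{E:Lipschitz}
	[f(x),f(y)] \le e^{2R}[x,y].
\end{equation}
Also, $u(x)=u(y)$ whenever $[x,y]<e^{-R}$.
Define $G=\sum_{i \ge 0} d^{-i-1} u \circ f^i$, so that $-R \le G \le 0$, and define
\[
	g(x,y) = -\log[x,y]+G(x)+G(y)+\frac{R}{d(d-1)}.
\]

We use the following standard facts; see \cite[Chapters 4, 8, and~10]{BR2010} and \cite{FRL2006}.
The functions $G$, $[\cdot,\cdot]$, and $g$ extend to the Berkovich line, and $G$ is continuous there.
If $\xi$ and $\xi'$ are the Berkovich points attached to $B(a,\rho)$ and $B(a',\rho')$,
then $[\xi,\xi']=\max([a,a'],\rho,\rho')$.
The canonical probability measure $\mu_f$ satisfies $f^*\mu_f=d\mu_f$,
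and $\int g(x,y)\,d\mu_f(y)=0$ for every $x$.
The form $\langle \nu,\nu' \rangle = \iint g \,d\nu\,d\nu'$ is positive semidefinite
on real linear combinations of Dirac masses at points attached to balls.

For a disk $D$, we write $\mu_f(D)$ for the measure of its closure in the Berkovich line.
The relation $f^*\mu_f=d\mu_f$ gives $\mu_f(f(A)) \le d\,\mu_f(A)$ for every compact set $A$.

For a set $X \subset \PP^1(\KK)$ of $N \ge 2$ points, define its \defi{energy} as
\[
	E(X) = \frac{1}{N^2} \sum_{\substack{x,y \in X \\ x \ne y}} g(x,y).
\]
Part~\eqref{I:Baker} of the next lemma is due to Baker~\cite{Baker2006},
and part~\eqref{I:missed ball} is a case of the method of~\cite{FRL2006}.
We include proofs because we need the dependence on $R$.

\begin{lemma}\label{L:energy}
There is an absolute constant $A$ for which the following hold.
\begin{enumerate}[\upshape (a)]
\item\label{I:mass} For every ball, $\mu_f(B(a,\rho)) \log(1/\rho) \le R$.
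\item\label{I:Baker} We have $E(X) \ge -AR (\log N)/N$.
\item\label{I:missed ball} If $D \subset D^+$ are balls of radii $\rho<\rho^+$,
and $X \cap D^+=\emptyset$, then
\[
	E(X) \ge \mu_f(D)^2 \log(\rho^+/\rho) - AR (\log N)/N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ and $\xi^+$ be the points attached to $B(a,\rho)$ and $B(a,\rho^+)$.
We allow $\rho^+=1$, in which case $\xi^+$ is the Gauss point.
Let $\ell=\log(\rho^+/\rho)$, and let
\[
	\varphi(x)=\log\max([x,a],\rho^+)-\log\max([x,a],\rho).
\]
Then $\varphi \ge 0$, and $\varphi=\ell$ on the closure of $B(a,\rho)$.
We have $g(x,\xi)-g(x,\xi^+)=\varphi(x)+G(\xi)-G(\xi^+)$.
Integrating against $\mu_f$ gives
\begin{equation}\label{E:potential}
	G(\xi^+)-G(\xi) = \int \varphi \, d\mu_f \ge \ell \, \mu_f(B(a,\rho)).
\end{equation}
Taking $\rho^+=1$ proves~\eqref{I:mass}.
If $R=0$, then $g \ge 0$, and every ball has measure $0$ by~\eqref{I:mass},
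so \eqref{I:Baker} and~\eqref{I:missed ball} hold.
Assume from now on that $R>0$.

Let $n=\lceil \log_d N \rceil$.
For $x \in X$, let $\hat{x}$ be the point attached to $B(x,e^{-2nR})$.
By~\eqref{E:Lipschitz}, each $u \circ f^i$ with $i<n$ is constant on this ball.
Hence $|G(\hat{x})-G(x)| \le Rd^{-n} \le R/N$.
It follows that $g(\hat{x},\hat{y}) \le g(x,y)+2R/N$ for $x \ne y$.
Also $g(\hat{x},\hat{x}) \le (2n+1)R$.
So the probability measure $\nu$ distributed uniformly over the $\hat{x}$, counted with
multiplicity, satisfies
\begin{equation}\label{E:smearing}
	0 \le \langle \nu,\nu \rangle \le E(X)+(2n+3)R/N.
\end{equation}
This proves~\eqref{I:Baker}.

In the situation of~\eqref{I:missed ball}, take $a \in D$,
and let $\tau$ be the Dirac mass at $\xi$ minus the Dirac mass at $\xi^+$.
Then $\langle \tau,\tau \rangle=\ell$.
Since $X$ misses $D^+$, we have $\varphi(\hat{x})=0$ for all $x \in X$,
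so $\langle \nu,\tau \rangle=G(\xi)-G(\xi^+)$.
The Cauchy--Schwarz inequality and~\eqref{E:potential} give
$\ell^2\mu_f(D)^2 \le \ell \langle \nu,\nu \rangle$.
Now apply~\eqref{E:smearing}.
\end{proof}

%****************************************************************************
\section{Trees near a repelling fixed point}\label{S:repelling}

\subsection{Images of disks}

Let $\phi$ be a nonconstant rational function with no pole on the disk $D=\{|z-a| \le s\}$,
and write $\phi=\phi(a)+\sum_{i \ge 1} c_i(z-a)^i$.
Then $\phi(D)$ is the disk about $\phi(a)$ of radius $\max_i |c_i|s^i$,
and the maximum is attained at some $i \le \deg\phi$; see \cite[Chapter~3]{Benedetto2019}.
Two consequences follow.
First, every subdisk of $\phi(D)$ is the image of a subdisk of $D$.
Second, if $D' \subseteq D$ is a disk, then
\begin{equation}\label{E:modulus}
	\log\frac{\rad D}{\rad D'} \ge \frac{1}{\deg\phi} \log\frac{\rad \phi(D)}{\rad \phi(D')}.
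\end{equation}

\begin{lemma}\label{L:images}
\hfill
\begin{enumerate}[\upshape (a)]
\item\label{I:lower} The image $f(B(a,\rho))$ contains a point at chordal distance
at least $e^{-R}\rho^d$ from $f(a)$.
\item\label{I:linear} Let $p$ be a fixed point whose multiplier $\lambda$ satisfies $|\lambda|>1$.
Then $|\lambda| \le e^R$.
If $[x,p]<e^{-R}$, then $[f(x),p]=|\lambda|\,[x,p]$.
If $\rho<e^{-R}$, then $f(B(p,\rho))=B(p,|\lambda|\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Chordal isometries in $\PGL_2(\KK)$ do not change $R$.
So we may assume that $a=f(a)=0$ in~\eqref{I:lower}, and that $p=0$ in~\eqref{I:linear}.
Write $f=f_1/f_0$, where $f_1=\sum_{i \ge 1} a_iz^i$ and $f_0=\sum_{i \ge 0} b_iz^i$
are the components of $F$.
\begin{enumerate}[\upshape (a)]
\item
The resultant is homogeneous of degree $d$ in the $a_i$, so $\max |a_i| \ge e^{-R}$.
Hence some $z$ with $|z| \le \rho$ has $|f_1(z)| \ge e^{-R}\rho^d$.
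Also $[f(z),0] \ge |f_1(z)|$.
\item
Since $a_0=0$, the resultant is divisible by $b_0$, so $|b_0| \ge e^{-R}$.
Since $\lambda=a_1/b_0$, we obtain $|\lambda| \le e^R$ and $|a_1| \ge e^{-R}$.
For $|z|<e^{-R}$, we then have $|f_0(z)|=|b_0|$ and $|f_1(z)|=|a_1z|$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Construction of the tree}

\begin{proposition}\label{P:tree}
Fix $d \ge 2$ and $c \in (0,1]$.
There exists $C_1=C_1(d,c)$ with the following property.
Suppose that $R>0$, and that $f$ has a fixed point $p$ whose multiplier satisfies
$\log|\lambda| \ge cR$.
Then for each $j \ge 1$ there is a tree of depth $j$ in $\PP^1(\KK)$ such that
\begin{enumerate}[\upshape (a)]
\item\label{I:preimages} the iterated preimages of $p$ fill the tree, and
\item\label{I:not filled} every set $X$ of $N \ge 2$ points that does not fill the tree satisfies
\[
	E(X) \ge \left(e^{-C_1j}-A\frac{\log N}{N}\right)R.
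\]
\end{enumerate}
Moreover, every ball centered at an iterated preimage of $p$ has positive $\mu_f$-measure.
\end{proposition}

\begin{proof}
Below, ``bounded'' means bounded in terms of $d$ and $c$.
Let $U=B(p,e^{-3R})$, and let $J=\lceil 7/c \rceil$.

\emph{Step 1: The complement of $f^J(U)$ is contained in a ball of radius $e^{-4R}$.}

Suppose that $b \notin f^J(U)$, and move $b$ to $\infty$ by an isometry.
Since $U \subseteq f^J(U)$, the set $U$ is now a disk in $\KK$ about $p$,
of Euclidean radius $e^{-3R}\max(1,|p|)^2$.
The function $f^J$ has no pole on $U$, and its derivative at $p$ is $\lambda^J$.
So $f^J(U)$ is a disk about $p$ of radius at least
$|\lambda|^Je^{-3R}\max(1,|p|)^2 \ge e^{4R}\max(1,|p|)^2$.
Such a disk contains $\{|z| \le e^{4R}\}$, which proves the claim.

By Lemma~\ref{L:energy}\eqref{I:mass}, a ball of radius $e^{-4R}$ has measure at most $1/4$.
Hence
\begin{equation}\label{E:mass of U}
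	\mu_f(U) \ge \tfrac{3}{4} d^{-J}.
\end{equation}
Every ball centered at an iterated preimage of $p$ has a forward image containing $U$,
by Lemma~\ref{L:images}\eqref{I:linear}.
This gives the last assertion of the proposition.

\emph{Step 2: There is a point $q \in U$ with $f^{J+2}(q)=p$ and $[q,p] \ge e^{-(2J+3)R}$.}

Since $p$ is not critical and $d \ge 2$, there exists $p_1 \ne p$ with $f(p_1)=p$.
By Lemma~\ref{L:images}\eqref{I:linear}, $[p_1,p] \ge e^{-R}$.
Choose $p_2$ with $f(p_2)=p_1$.
By~\eqref{E:Lipschitz}, both $[p_2,p_1]$ and $[p_2,p]$ are at least $e^{-3R}$.
By Step~1, at least one of $p_1$ and $p_2$ equals $f^J(q)$ for some $q \in U$.
The lower bound on $[q,p]$ follows from~\eqref{E:Lipschitz}.

\emph{Step 3: Two branches.}

From now on, use a coordinate, obtained by an isometry, in which $p=0$.
Let $\rho=e^{-(2J+7)R}$.
The balls $U_0=B(p,\rho)$ and $U_1=B(q,\rho)$ are disjoint and contained in $U$.
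By~\eqref{E:Lipschitz}, for $i \le J+2$ the set $f^i(U_1)$ lies in a ball of radius $e^{-3R}$,
so it is itself a ball.
By repeated use of Lemma~\ref{L:images}\eqref{I:lower},
$f^{J+2}(U_1)=B(p,e^{-\kappa R})$ with $\kappa \ge 3$ bounded.
By Lemma~\ref{L:images}\eqref{I:linear}, each further iteration multiplies the radius by
$|\lambda| \in [e^{cR},e^R]$, as long as the radius is less than $e^{-R}$.
The same applies to $U_0$.
Hence there are bounded positive integers $n_0$ and $n_1$ such that
\[
	U \subseteq f^{n_i}(U_i) \subseteq B(p,e^{-2R}) \qquad (i=0,1).
\]
In particular, $f^{n_i}$ has no pole on $U_i$.
Let $n=\max(n_0,n_1)$.

\emph{Step 4: The tree.}

We construct disks $D_w \subseteq U$ and integers $m_w \le n|w|$
such that $f^{m_w}(D_w)=U$.
Start with $D_\emptyset=U$ and $m_\emptyset=0$.
Given $D_w$ and $i \in \{0,1\}$, choose a subdisk of $D_w$ that $f^{m_w}$ maps onto $U_i$.
Inside it, choose a disk $D_{wi}$ that $f^{m_w+n_i}$ maps onto $U$, and let $m_{wi}=m_w+n_i$.
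The disks $D_{w0}$ and $D_{w1}$ are disjoint, because $U_0$ and $U_1$ are.
The $D_w$ with $|w| \le j$ form a tree, and \eqref{I:preimages} holds because $p \in U$.

Suppose that $X$ misses $D_w$, where $|w| \le j$.
We have $f^{m_w}(D_{w0}) \subseteq U_0$, so \eqref{E:modulus} gives
\[
	\log\frac{\rad D_w}{\rad D_{w0}} \ge d^{-nj}R.
\]
By~\eqref{E:mass of U}, $\mu_f(D_{w0}) \ge \frac{3}{4} d^{-n(j+1)-J}$.
Applying Lemma~\ref{L:energy}\eqref{I:missed ball} to $D_{w0} \subset D_w$
proves~\eqref{I:not filled}.
\end{proof}

%****************************************************************************
\section{Uniform boundedness of small solutions}\label{S:global}

\subsection{Multipliers and heights}

For a finite extension $L$ of $K$ and a place $v$ of $L$ trivial on $k$,
let $|x|_v=\exp(-\ord_v(x)/[L:K])$.
Sums over $v$ are taken in any $L$ over which the objects concerned are defined.
They do not depend on the choice of $L$.

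Let $\mathrm{M}_d=\Rat_d/\PGL_2$ be the moduli space of maps of degree $d$;
it is an affine variety over $\Q$ \cite{Silverman1998}.
The elementary symmetric functions of the multipliers at the fixed points of $f,f^2,\ldots,f^{n'}$
define a morphism $\sigma$ from $\mathrm{M}_d$ to an affine space.
McMullen~\cite[Corollary~2.3]{McMullen1987} proved that for some $n'=n'(d)$,
every positive-dimensional component of a fiber of $\sigma$ consists of Latt\`es maps.
Fix such an $n'$, and let $n=n'!$.

For $f \in \Kbar(z)$ of degree $d$, let
\[
	\ell_v(f) = \log\max\bigl(\{1\} \cup
	\{|\lambda|_v : \lambda \text{ is the multiplier of a fixed point of } f^n\}\bigr),
\]
and let $\ell(f)=\sum_v \ell_v(f)$.
These quantities are invariant under conjugation.
Let $R_v(f)$ be the number $R$ of Section~\ref{S:energy} for the map $f^n$ at $v$.
By the product formula, $\sum_v R_v(f)=2d^n h(f^n)$.
The coefficients of $f^n$ are forms of degree less than $d^n$ in those of $f$,
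so $h(f^n) \le d^n h(f)$.
Together with Lemma~\ref{L:images}\eqref{I:linear}, this gives
\begin{equation}\label{E:R and ell}
	\ell_v(f) \le R_v(f) \qquad\text{and}\qquad \sum_v R_v(f) \le 2d^{2n}h(f).
\end{equation}

\begin{lemma}\label{L:heights}
There exists $C_0=C_0(d)$ such that every non-Latt\`es $f \in \Kbar(z)$ of degree $d$
is conjugate over $\Kbar$ to a map $f_*$ with $h(f_*) \le C_0 \ell(f)$.
If $f$ is also not isotrivial, then $\ell(f)>0$ and $\hmin(f)>0$.
\end{lemma}

\begin{proof}
Let $\mathrm{M}^\circ \subseteq \mathrm{M}_d$ be the open set of points
that are isolated in their fiber of $\sigma$.
It contains the class of $f$.
By noetherian induction, there is a finite union $V$ of locally closed subvarieties of $\Rat_d$,
defined over $\Qbar$, that maps onto $\mathrm{M}^\circ$ with finite fibers.
Then $f$ is conjugate to some $f_* \in V(\Kbar)$, and $\sigma$ has finite fibers on $V$.

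Let $W$ be an irreducible locally closed subvariety of $V$ over $\Qbar$.
Choose a coefficient that does not vanish identically on $W$.
The ratio of any other coefficient to this one is algebraic over the field generated by the
coordinates of $\sigma|_W$.
Consider the dense open subset of $W$ on which the chosen coefficient and the leading coefficients
of these algebraic relations are nonzero.
For $\Kbar$-points of this subset, the relations give $h(f_*) \le C_W h(\sigma(f_*))$.
There is no additive constant, since $\Qbar \subseteq k$.
By noetherian induction, $h(f_*) \le C' h(\sigma(f_*))$ on all of $V(\Kbar)$,
with $C'$ depending only on $d$.

For $i \le n'$, each multiplier of a fixed point of $f^i$ has a positive power
that is the multiplier of a fixed point of $f^n$.
Hence $h(\sigma(f)) \le (d^{n'}+1)\ell(f)$, which proves the first statement.

If $\ell(f)=0$, then $h(f_*)=0$, so $f$ is isotrivial.
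Finally, \eqref{E:R and ell} applies to every conjugate of $f$, so $\ell(f) \le 2d^{2n}\hmin(f)$.
\end{proof}

\subsection{Summing the energies}

\begin{proof}[Proof of Theorem~\ref{T:uniform}]
Let $X$ be a set of $N \ge 2$ solutions of~\eqref{E:ODE},
all satisfying $\hhat_f(x) \le \varepsilon \hmin(f)$.
Let $f_*=\gamma f \gamma^{-1}$ be as in Lemma~\ref{L:heights}.
Choose a finite extension $L$ of $K$ over which $f$, $\gamma$, $P$, the points of $X$,
and the fixed points of $f^n$ are all defined.

Write $\ell_v=\ell_v(f)$, $R_v=R_v(f_*)$, and $\mathcal{R}=\sum_v R_v$.
By Lemma~\ref{L:heights} and~\eqref{E:R and ell}, there exists $c=c(d) \in (0,1]$ such that
\begin{equation}\label{E:comparison}
	\sum_v \ell_v \ge 2c\mathcal{R} \qquad\text{and}\qquad
	\mathcal{R} \ge \ell(f) \ge \hmin(f)/C_0>0.
\end{equation}
Let $S$ be the set of places with $\ell_v \ge cR_v>0$.
The places outside $S$ contribute at most $c\mathcal{R}$ to $\sum_v \ell_v$, so
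\begin{equation}\label{E:enough places}
	\sum_{v \in S} R_v \ge \sum_{v \in S} \ell_v \ge c\mathcal{R}.
\end{equation}

For each $v$, let $\KK_v$ be a completed algebraic closure of $L_v$,
and let $E_v$ be the energy of $\gamma(X)$ for the map $f_*^n$ over $\KK_v$.
For distinct $x,y \in \PP^1(L)$, the product formula gives
$\sum_v g_v(x,y)=\hhat_{f_*}(x)+\hhat_{f_*}(y)$; see \cite[Chapter~10]{BR2010}.
Hence
\begin{equation}\label{E:upper}
	\sum_v E_v \le 2\varepsilon\hmin(f).
\end{equation}

Let $j=m(r+1)+1$.
We claim that for every $v$, the set $\gamma(X)$ fills no tree of depth $j$ in $\PP^1(\KK_v)$.
Suppose that it does.
Applying $\gamma^{-1}$, we obtain a tree $(D_w)$ filled by $X$.
One of $D_0$ and $D_1$ omits $\infty$,
so $X$ fills a tree of depth $m(r+1)$ made of disks in $\KK_v$.
Let $t \in L$ be a uniformizer at $v$, so that $L_v=k((t))$.
Intersecting the disks with $L_v$ gives a tree in $k((t))$ filled by $X$.
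On $L$ we have $\delta=a\theta$ for some $a \in L^\times$.
Therefore $(x,\delta x,\ldots,\delta^r x)$ is obtained from $\nabla x$
by an invertible linear transformation over $L$ that does not depend on $x$.
So \eqref{E:ODE} is equivalent to an equation of the kind treated in Proposition~\ref{P:no tree},
with the same $r$ and $m$.
This contradiction proves the claim.

Let $\eta=e^{-C_1j}$, where $C_1=C_1(d^n,c)$.
For $v \in S$, the claim and Proposition~\ref{P:tree}\eqref{I:not filled} give
$E_v \ge (\eta-A(\log N)/N)R_v$.
For $v \notin S$, Lemma~\ref{L:energy}\eqref{I:Baker} gives $E_v \ge -A((\log N)/N)R_v$.
Summing, and using \eqref{E:enough places} and~\eqref{E:upper}, we obtain
\[
	2\varepsilon\hmin(f) \ge \left(c\eta-A\frac{\log N}{N}\right)\mathcal{R}.
\]
By~\eqref{E:comparison}, either $A(\log N)/N>c\eta/2$ or $\varepsilon \ge c\eta/(4C_0)$.
The first alternative implies $N \le (2A/(c\eta))^2$.
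Since $j \le 2m(r+1)$, for $C$ sufficiently large in terms of $d$
the second alternative fails when $\varepsilon=C^{-m(r+1)}$,
and the first gives $N \le C^{m(r+1)}$.
\end{proof}

\subsection{The exceptional maps}

We recall the shape of Manin's homomorphism for $E \colon y^2=x(x-1)(x-s)$.
Multiplying $\delta$ by an element of $\Kbar^\times$ does not change the order or degree
of an equation, so we may assume that $\delta s \in \{0,1\}$.
Then there is a homomorphism $M \colon E(\Kbar) \to \Kbar$ given at the points with $y \ne 0$ by
\begin{equation}\label{E:Manin}
	M = \Phi(x,\delta x,\delta^2 x)/y^3,
\end{equation}
where $\Phi$ is a polynomial over $\Kbar$ of absolutely bounded degree.
If $\delta s=0$, take the logarithmic derivative $M=\delta x/y$.
If $\delta s=1$, take the map of~\cite{Manin1963}, for which $\Phi$ involves $\delta^2x$.

\begin{proof}[Proof of Theorem~\ref{T:classification}]
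The implications \eqref{I:all}$\Rightarrow$\eqref{I:infinitely many}$\Rightarrow$\eqref{I:small}
are immediate, and \eqref{I:small}$\Rightarrow$\eqref{I:special} follows from
Theorem~\ref{T:uniform}.

Assume~\eqref{I:special}.
Condition~\eqref{I:all} is unaffected by conjugating $f$ or by discarding finitely many points.
If $f \in k(z)$, then its preperiodic points satisfy $\delta x=0$.
If $f$ is Latt\`es and not isotrivial, then by~\cite{Milnor2006} it is conjugate to the map
on $x$-coordinates induced by $Q \mapsto aQ+b$ on some $E$ as above,
where $a \in \Z$ and $2b=0$.
Its preperiodic points are the $x$-coordinates of torsion points.
All but finitely many of them satisfy $\Phi=0$.
\end{proof}

%****************************************************************************
\section{Equations in several variables}\label{S:several variables}

Write $\Kbar\{y_1,\ldots,y_n\}$ for the ring of differential polynomials in $n$ variables.

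\begin{lemma}\label{L:dense}
Suppose that $f$ is neither isotrivial nor Latt\`es.
Let $\Sigma$ be a Zariski dense subset of $\Kbar^n$ consisting of points with preperiodic coordinates.
Then no nonzero $Q \in \Kbar\{y_1,\ldots,y_n\}$ vanishes on $\Sigma$.
\end{lemma}

\begin{proof}
Enlarge $K$ so that $f$ and $Q$ are defined over $K$.
By Lemma~\ref{L:heights}, after replacing $f$ by an iterate,
there is a place $v$ of $K$ at which $f$ has a repelling fixed point $p$.
Embed $\Kbar$ in the completion $\KK$ of the field of Puiseux series in a uniformizer $t$ at $v$.
On $\Kbar$ we have $\delta=a\theta$ with $a \in K^\times$, and $\theta$ extends continuously to $\KK$.
So $Q$ defines a continuous function on $\KK^n$.

Let $\Lambda \subset \Kbar$ be the set of iterated preimages of $p$ other than $\infty$.
By Proposition~\ref{P:tree}\eqref{I:preimages}, $\Lambda$ fills trees in $\KK$ of every depth.
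Any finite subset of $\Kbar$ lies in $k((t^{1/e}))$ for some $e$.
Hence, by Proposition~\ref{P:no tree}, no nonzero element of $\Kbar\{y\}$ vanishes on $\Lambda$.
By induction on $n$, the polynomial $Q$ does not vanish identically on $\Lambda^n$.

The set $\Sigma$ is countable and Zariski dense,
so it contains a sequence that meets each proper closed subvariety only finitely often.
These points have canonical height $0$ for $(f,\ldots,f)$.
By the equidistribution theorem over function fields \cite{Faber2009,Gubler2008},
their Galois orbits are equidistributed at $v$ for the canonical measure of $(f,\ldots,f)$.
The image of that measure in the product of $n$ Berkovich lines is $\mu_f^{\otimes n}$;
see \cite{CL2006}.
By the last assertion of Proposition~\ref{P:tree},
every neighborhood in $\KK^n$ of a point of $\Lambda^n$ therefore contains
a Galois conjugate of a point of $\Sigma$.

Suppose that $Q$ vanishes on $\Sigma$.
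Since $\delta$ commutes with the Galois action, $Q$ vanishes on all these conjugates.
By continuity it vanishes on $\Lambda^n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:several variables}]
By treating the components separately,
we may assume that the Zariski closure $V$ of $\Sigma$ is irreducible.
Let $\mathfrak{p}$ be the radical differential ideal generated by the ideal of $V$.
Its elements vanish on $V(\Kbar)$, and it is prime by Kolchin's irreducibility theorem
\cite[Chapter~IV, Proposition~10]{Kolchin1973}.
Reorder the coordinates so that $y_1,\ldots,y_e$ form a transcendence basis of $\Kbar(V)$.
The domain $\Kbar\{y_1,\ldots,y_n\}/\mathfrak{p}$ is algebraic over the image of
$\Kbar\{y_1,\ldots,y_e\}$, because derivatives of algebraic elements are algebraic.

Let $P$ be a differential polynomial vanishing on $\Sigma$, and suppose that $P \notin \mathfrak{p}$.
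Take an algebraic relation of least degree for $P$ over that image.
Its constant term lifts to a nonzero $Q \in \Kbar\{y_1,\ldots,y_e\}$ lying in $(P)+\mathfrak{p}$.
Then $Q$ vanishes on the projection of $\Sigma$ to $\Aff^e$.
That projection is Zariski dense, which contradicts Lemma~\ref{L:dense}.
Hence $P \in \mathfrak{p}$.
\end{proof}

%****************************************************************************
\section{Preperiodic points of complex maps}\label{S:complex}

\begin{proof}[Proof of Corollary~\ref{C:complex}]
The point of $\mathrm{M}_d(\C)$ defined by $f$ is not algebraic,
so some regular function on $\mathrm{M}_d$ over $\Q$ takes a transcendental value $t$ there.
Extend $t$ to a transcendence basis of $\C$ over $\Q$,
and let $k$ be the algebraic closure in $\C$ of the field generated by the other basis elements.
Let $K=k(t)$ and $\delta=d/dt$.
Then $\Kbar=\C$, and $f$ is not isotrivial.
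By Theorem~\ref{T:uniform}, it suffices to show that each set, apart from at most three points,
satisfies a differential equation whose order and degree are bounded in terms of $\rho$.
\begin{enumerate}[\upshape (a)]
\item
The subspace spans a $k$-vector space of dimension $\rho' \le \rho$.
The Wronskian construction gives a monic linear differential operator of order $\rho'$
that annihilates it.
\item
An affine change of the coordinate $x$ does not alter the order or degree of an equation,
so we may assume that $E$ is $y^2=x(x-1)(x-s)$.
The set $M(\Gamma)$ spans a $k$-vector space of dimension $\rho' \le \rho$,
so it is annihilated by a monic linear operator $\mathcal{L}$ of order $\rho'$.
By~\eqref{E:Manin}, the points of $\Gamma$ with $y \ne 0$ satisfy
$y^{2\rho'+3}\mathcal{L}(\Phi/y^3)=0$.
The left side is a polynomial in $x,\delta x,\ldots,\delta^{\rho'+2}x$ of degree $O(\rho+1)$.
It is nonzero, since its highest derivative occurs with a nonzero coefficient.
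\item
Fix $j_0$ in the set.
If $j_0 \in k$, then the whole set lies in $k$ and satisfies $\delta j=0$.
Otherwise, every $j$ in the set satisfies $\chi(j)=\chi(j_0)$, where
\[
	\chi(j) = \frac{\delta^3 j}{\delta j}-\frac{3}{2}\left(\frac{\delta^2 j}{\delta j}\right)^2
	+\frac{j^2-1968j+2654208}{2j^2(j-1728)^2}\,(\delta j)^2;
\]
see \cite{Buium1995} and \cite{FS2018}.
Clearing denominators gives an equation of order $3$ and absolutely bounded degree.\qedhere
\end{enumerate}
\end{proof}

%****************************************************************************
\begin{thebibliography}{ADH17}

\bibitem[ADH17]{ADH2017}
M.~Aschenbrenner, L.~van den Dries, and J.~van der Hoeven,
\emph{Asymptotic differential algebra and model theory of transseries},
Ann. of Math. Stud. 195, Princeton Univ. Press, 2017.

\bibitem[Bak06]{Baker2006}
M.~Baker, \emph{A lower bound for average values of dynamical Green's functions},
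Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem[Bak09]{Baker2009}
M.~Baker, \emph{A finiteness theorem for canonical heights attached to rational maps over function fields},
J. Reine Angew. Math. \textbf{626} (2009), 205--233.

\bibitem[BR10]{BR2010}
M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line},
Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

\bibitem[BB95]{BB1995}
P.-G.~Becker and W.~Bergweiler, \emph{Hypertranscendency of conjugacies in complex dynamics},
Math. Ann. \textbf{301} (1995), 463--468.

\bibitem[Ben05]{Benedetto2005}
R.~L.~Benedetto, \emph{Heights and preperiodic points of polynomials over function fields},
Int. Math. Res. Not. (2005), no.~62, 3855--3866.

\bibitem[Ben19]{Benedetto2019}
R.~L.~Benedetto, \emph{Dynamics in one non-archimedean variable},
Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem[Bui92]{Buium1992}
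A.~Buium, \emph{Intersections in jet spaces and a conjecture of S.~Lang},
Ann. of Math. (2) \textbf{136} (1992), 557--567.

\bibitem[Bui95]{Buium1995}
A.~Buium, \emph{Geometry of differential polynomial functions, III: moduli spaces},
Amer. J. Math. \textbf{117} (1995), 1--73.

\bibitem[CL06]{CL2006}
A.~Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich},
J. Reine Angew. Math. \textbf{595} (2006), 215--235.

\bibitem[DP20]{DP2020}
J.~R.~Doyle and B.~Poonen,
\emph{Gonality of dynatomic curves and strong uniform boundedness of preperiodic points},
Compos. Math. \textbf{156} (2020), 733--743.

\bibitem[Fab09]{Faber2009}
X.~W.~C.~Faber, \emph{Equidistribution of dynamically small subvarieties over the function field of a curve},
Acta Arith. \textbf{137} (2009), 345--389.

\bibitem[FRL06]{FRL2006}
C.~Favre and J.~Rivera-Letelier,
\emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective},
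Math. Ann. \textbf{335} (2006), 311--361.

\bibitem[FS18]{FS2018}
J.~Freitag and T.~Scanlon, \emph{Strong minimality and the $j$-function},
J. Eur. Math. Soc. \textbf{20} (2018), 119--136.

\bibitem[GNY18]{GNY2018}
D.~Ghioca, K.~D.~Nguyen, and H.~Ye,
\emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture
for endomorphisms of $(\PP^1)^n$},
Compos. Math. \textbf{154} (2018), 1441--1472.

\bibitem[Gub08]{Gubler2008}
W.~Gubler, \emph{Equidistribution over function fields},
Manuscripta Math. \textbf{127} (2008), 485--510.

\bibitem[Hru96]{Hrushovski1996}
E.~Hrushovski, \emph{The Mordell--Lang conjecture for function fields},
J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

\bibitem[HP00]{HP2000}
E.~Hrushovski and A.~Pillay,
\emph{Effective bounds for the number of transcendental points on subvarieties of semi-abelian varieties},
Amer. J. Math. \textbf{122} (2000), 439--450.

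\bibitem[Ing18]{Ingram2018}
P.~Ingram, \emph{The critical height is a moduli height},
Duke Math. J. \textbf{167} (2018), 1311--1346.

\bibitem[JX26]{JX2026}
Z.~Ji and J.~Xie,
\emph{Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation},
preprint, 2026, \texttt{arXiv:2607.12561}.

\bibitem[Kol73]{Kolchin1973}
E.~R.~Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, 1973.

\bibitem[Man63]{Manin1963}
Yu.~I.~Manin, \emph{Rational points on algebraic curves over function fields},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963), 1395--1440.

\bibitem[McM87]{McMullen1987}
C.~McMullen, \emph{Families of rational maps and iterative root-finding algorithms},
Ann. of Math. (2) \textbf{125} (1987), 467--493.

\bibitem[Mil06]{Milnor2006}
J.~Milnor, \emph{On Latt\`es maps}, Dynamics on the Riemann sphere,
Eur. Math. Soc., 2006, pp.~9--43.

\bibitem[Mor96]{Morton1996}
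P.~Morton, \emph{On certain algebraic curves related to polynomial maps},
Compositio Math. \textbf{103} (1996), 319--350.

\bibitem[Sil98]{Silverman1998}
J.~H.~Silverman, \emph{The space of rational maps on $\PP^1$},
Duke Math. J. \textbf{94} (1998), 41--77.

\end{thebibliography}

\end{document}
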